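\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\cH}{\mathcal H}
\newcommand{\cR}{\mathcal R}
\newcommand{\cL}{\mathcal L}
\newcommand{\cF}{\mathcal F}

\title{Sharp localization thresholds for the stability\\ of viscous shock profiles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
By splitting the perturbation into shock-layer and far-field parts, we determine
on the $L^p$ scale how much localization is needed for nonlinear stability of
spectrally stable shock profiles of strictly parabolic systems of conservation
laws. Lax and undercompressive profiles of any amplitude are asymptotically
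orbitally stable in $H^1$, with no integrability assumption and no entropy. Under
$L^1\cap H^1$ perturbations, profiles of every type, including overcompressive
and mixed, are stable with a phase of finite total variation, which converges at
a rate governed by the tail of the data. Examples show that orbital stability
can fail in $L^p$ for every $p>2$, and convergence of the phase for every $p>1$.
This replaces the decay hypothesis $(1+|x|)^{-3/2}$ of Howard and Zumbrun by the
optimal ones, and answers for strictly parabolic systems questions of Yang and
Zumbrun.
\end{abstract}

\section{Introduction}

Howard and Zumbrun \cite{HZ}, using the Green function bounds of \cite{ZH,MZ1},
proved that a spectrally stable shock profile of a strictly parabolic system is
nonlinearly stable, with convergent phase, whatever its amplitude or type. Their
perturbations are bounded by a small multiple of $(1+|x|)^{-3/2}$; see \cite{RZ}
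for the extension to real viscosity. For perturbations that are only integrable,
orbital stability is due to Mascia and Zumbrun \cite{MZ2} in the Lax case and to
Yang and Zumbrun \cite{YZ} in the undercompressive case. The latter authors treat
data in $L^1\cap H^4$, or $L^1\cap H^1$ for strictly parabolic systems, and show
that the phase stays bounded. They pose as open problems its convergence, at a
rate depending on the tail of the data, and the treatment of overcompressive
profiles. Without integrability, the method of $a$-contraction gives stability
under $H^1$ perturbations for weak extremal shocks of genuinely nonlinear systems
with a convex entropy \cite{KVW,KMV}, and for certain large scalar shocks
\cite{VWZ}.

The aim of this paper is to find the exact amount of localization required. We
show that, for profiles that are unique up to translation, the spectral
condition alone implies stability in $H^1$. We then show that integrability gives
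convergence of the phase for profiles of all types. Neither Lebesgue exponent can
be increased.

\medskip
Let $\bar u(x)$, $\bar u(\pm\infty)=u_\pm$, be a shock profile, stationary after a
change of frame, of
\begin{equation}\label{pde}
u_t=\cF(u):=(B(u)u_x-f(u))_x,\qquad u\in\R^n .
\end{equation}
Write $A_\pm=df(u_\pm)$, $B_\pm=B(u_\pm)$. Our hypotheses are those of \cite{HZ}.

\medskip
(H0) $f$ and $B$ are of class $C^2$.

(H1) The eigenvalues of $B$ have positive real part.

(H2) The eigenvalues of $A_\pm$ are real, simple and nonzero.

(H3) For some $c>0$ and all real $\xi$, the eigenvalues of
$-i\xi A_\pm-\xi^2B_\pm$ have real part at most $-c\xi^2$.

(H4) The profiles near $\bar u$ joining $u_-$ to $u_+$ form a smooth
$\ell$-dimensional manifold $\{\bar u^\delta\}$, with $\bar u^0=\bar u$.

($\mathcal D$) The Evans function of the linearization $L$ of $\cF$ at $\bar u$
has exactly $\ell$ zeros in $\operatorname{Re}\lambda\ge0$, all at $\lambda=0$.

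\medskip
For pure Lax and undercompressive profiles, $\ell=1$ and
$\bar u^\delta=\bar u(\cdot-\delta)$. Overcompressive and mixed profiles admit
deformations as well as translations. Throughout, $\tilde u$ is the solution of
\eqref{pde} with data $\bar u+u_0$.

\begin{theorem}\label{T1}
Assume (H0)--(H4), ($\mathcal D$), and $\ell=1$. If $E_0=\|u_0\|_{H^1}$ is
sufficiently small, then $\tilde u$ exists globally, and there is $\delta\in C^1$
such that $v=\tilde u(\cdot+\delta(t),t)-\bar u$ satisfies
\[
\sup_{t\ge0}\|v\|_{H^1}^2+\int_0^\infty\big(\|v_x\|_{H^1}^2+|\dot\delta|^2\big)dt
+\sup_x\int_0^\infty|v(x,t)|^2dt\le CE_0^2 .
\]
Moreover, $\|v(t)\|_{H^1}+|\dot\delta(t)|\to0$ as $t\to\infty$.
\end{theorem}

\begin{theorem}\label{T2}
Assume (H0)--(H4) and ($\mathcal D$), with $\ell$ arbitrary, and fix $0<\nu<1/4$.
If $E_0=\|u_0\|_{L^1}+\|u_0\|_{H^1}$ is sufficiently small, then $\tilde u$ exists
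globally, and there is $\delta\in C^1$ such that
\begin{align*}
\|\tilde u(t)-\bar u^{\delta(t)}\|_{L^p}&\le CE_0(1+t)^{-\frac12(1-\frac1p)},
\qquad 1\le p\le\infty,\\
|\delta(t)|+(1+t)^{1/2}|\dot\delta(t)|&\le CE_0,\\
\int_t^\infty|\dot\delta(s)|\,ds&\le C\|u_0\|_{L^1(|x|\ge t/C)}+CE_0(1+t)^{-\nu}.
\end{align*}
In particular, $\delta(t)$ converges as $t\to\infty$.
\end{theorem}

\begin{theorem}\label{T3}
There are examples as follows, with $B=I$ and $f$ quadratic, satisfying
(H0)--(H4) and ($\mathcal D$).

(i) For each $p\in(2,\infty]$, a Lax profile and a sequence of perturbations in
$C_c^\infty$, tending to zero in $W^{s,p}$ for every $s$, along which
$\sup_t\inf_\delta\|\tilde u(t)-\bar u^\delta\|_{L^q}\to\infty$ for all
$1\le q\le\infty$.

(ii) A Lax profile, and a function $u_*$ lying in $W^{s,p}$ for all $s$ and all
$p>1$, such that $\delta(t)\to\infty$ for $u_0=\eps u_*$ and every small $\eps>0$.

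(iii) An overcompressive profile, and a function $u_*$ as in (ii), such that
$\|\tilde u(t)\|_{L^\infty}\to\infty$ for $u_0=\eps u_*$ and every $\eps>0$.
\end{theorem}

Thus, for perturbations small in $W^{2,p}$, condition ($\mathcal D$) guarantees
orbital stability of profiles with $\ell=1$ exactly when $p\le2$. It guarantees
convergence of the phase exactly when $p=1$.

\begin{remark}\rm
H\"older data are covered after an initial layer. If $u_0$ is bounded in
$C^\alpha$ and small in $L^2$, the short-time theory of \cite[\S11]{ZH} gives a
solution on a fixed interval $[0,t_1]$. There $\tilde u-\bar u$ solves a linear
divergence-form system with H\"older coefficients, whose Green function and its
$x$-derivative obey heat kernel bounds. So at time $t_1$ its $H^1$ norm is
$O(\|u_0\|_{L^2})$ and its $L^1$ norm is $O(\|u_0\|_{L^1})$, and Theorems \ref{T1}
and \ref{T2} apply from then on. This includes the data of \cite{HZ}. For those
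more localized data, \cite{HZ} gives pointwise bounds and the phase rate
$t^{-1/2}$, which we do not recover. Unlike \cite{RZ,YZ}, we do not treat
degenerate viscosity.
\end{remark}

\begin{remark}\rm
For $L^2$ data, the self-interaction $(u_i^2)_x$ of a characteristic mode is too
large to be treated as a source in Duhamel's formula. We keep it in a scalar
conservation law, and use the linearization at the shock only for exponentially
localized sources.

Several ingredients have well-known antecedents. The localized phase condition is
discussed in \cite{Z}, and time integrals at fixed $x$ are the vertical estimates
of \cite{YZ}. Interactions between different families are bounded by Glimm's
functional \cite{Gl} (see \cite{BB} for the viscous case), applied to squares as
in the bilinear virial identities of \cite{PV}. The quadratic correction $q_i$
below expresses the cancellation behind the coupled waves of \cite{SX,L}.
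Separating a free wave from a remainder that decays in an exponential weight
follows work on solitary waves \cite{PW,MT}. The example in Theorem \ref{T3}(i)
rests on three-wave resonance, as in \cite{MR,JMR}.
\end{remark}

{\bf Plan of the paper.} Section \ref{lin} collects the linear estimates. Theorems
\ref{T1} and \ref{T2} are proved in Sections \ref{L2} and \ref{L1}, assuming some
technical lemmas. Section \ref{ex} contains the examples, and Section \ref{tech}
the deferred proofs.

\section{Linearized estimates}\label{lin}

We write $\br x=(1+x^2)^{1/2}$, and $\|\cdot\|_p$, $\|\cdot\|_{p,q}$ for the norms
of $L^p_x$, $L^p_tL^q_x$. The time interval is $[0,T]$ unless indicated, and
constants implicit in $\lesssim$ do not depend on it. The symbol $*$ denotes
convolution in space and time, starting from the initial time. Set
\[
\|z\|_X=\|z\|_{\infty,2}+\|z_x\|_{2,2}+\|z\|_{L^\infty_xL^2_t},\qquad
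\|z\|_{X^1}=\|z\|_X+\|z_x\|_X .
\]
Since $\|z\|_\infty^2\le2\|z\|_2\|z_x\|_2$, we have $\|z\|_{4,\infty}\lesssim\|z\|_X$
and $\|z\|_{\infty,\infty}+\|z_x\|_{2,\infty}\lesssim\|z\|_{X^1}$.

Parametrize the profiles as $\bar u^\delta(x)=U(x-\delta_1,\delta')$, with
$\delta_1\in\R$ and $\delta'\in\R^{\ell-1}$ small. Let $\Phi=(-U_x,U_{\delta'})$ and
$\Phi_0=\Phi|_{\delta'=0}$, so that $L\Phi_0=0$. The endstates are hyperbolic rest
points of the profile equation \cite{ZH}. Hence, for some $\eta>0$ and
$w(x):=e^{-\eta\br x}$,
\begin{equation}\label{prof}
|\partial_x^j(U-u_\pm)|+|\partial_x^j\Phi|\lesssim w^4,\qquad \pm x\ge0,\quad j\le2 .
\end{equation}
Fix $\psi\in C_c^\infty(\R;\R^{\ell\times n})$ with $\int\psi\Phi_0=I$, and put
$\Pi z=\Phi_0\int\psi z$.

Condition ($\mathcal D$) enters only through the following weakened form of
\cite[Proposition 1]{HZ}; see also \cite[Proposition 3.1]{RZ}.

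\begin{proposition}[\cite{ZH,MZ1,HZ}]\label{green}
Under (H0)--(H4) and ($\mathcal D$), the kernel of $e^{Lt}$ has the form
$\Phi_0(x)e(y,t)+\tilde G(x,t;y)$, where for $t\ge1$
\[
|\tilde G|\le Ce^{-(|x-y|+t)/C}+C\sum_{(a,c)}t^{-1/2}e^{-(x-cy-at)^2/Ct},
\]
the sum being over finitely many real pairs $(a,c)$ with $a\ne0$.
\end{proposition}

For $t\ge1$, then, $\tilde G$ is bounded, and it is exponentially small in $t$
where $|x|+|y|\le t/C'$. So $w(x)\tilde Gw(y)$ has exponentially small
Hilbert--Schmidt norm. As $(I-\Pi)\Phi_0=0$, and $e^{Lt}$ is bounded on $L^2$ for
$t\le1$, we obtain for all small $\theta>0$
\begin{equation}\label{locdecay}
\|w(I-\Pi)e^{Lt}z\|_2\lesssim e^{-2\theta t}\|w^{-1}z\|_2,\qquad t\ge0 .
\end{equation}

We also need the operators $L_\pm=B_\pm\partial_x^2-A_\pm\partial_x$. When working
at one endstate, we choose coordinates in which $A_\pm=\operatorname{diag}(a_j)$,
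and write $B_\pm=(B_{ij})$, $\beta_j=B_{jj}$. By (H3), $\beta_j>0$. Let $\Gamma$ be
the kernel of $e^{L_\pm t}$, and $K_j$ the fundamental solution of
$\cL_j=\partial_t+a_j\partial_x-\beta_j\partial_x^2$. Set
\[
K=\operatorname{diag}(K_j),\quad \Gamma^1=\Gamma-K,\quad
\cH(x,t)=\sum_jt^{-1/2}\Big(1+\frac{|x-a_jt|}{\sqrt t}\Big)^{-6},
\]
and $\cH_1=t^{-1/2}\br t^{-1/2}\cH$. Because $a_j\ne0$, direct integration gives
$\int\cH\,dx+\int_0^\infty\cH\,dt\lesssim1$ and, for $\alpha=0,\pm\frac12$,
\begin{equation}\label{Hint}
\begin{aligned}
\iint w(x)\,t^{-\alpha}\cH(x-y,t)\,dx\,dt&\lesssim\br y^{-\alpha},\\
\iint w(x)\,\cH_1(x-y,t)\,dx\,dt&\lesssim\br y^{-1}.
\end{aligned}
\end{equation}

\begin{lemma}[Endstate estimates]\label{end}
For $k=0,1$,
\[
|\partial_x^k\Gamma|\lesssim t^{-k/2}\cH,\qquad
|\partial_x^k\Gamma^1|\lesssim t^{-k/2}\br t^{-1/2}\cH .
\]
If $z_t-L_\pm z=F_x+g$, or $\cL_jz=F_x+g$, then
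\[
\|z\|_X\lesssim\|z(0)\|_2+\|F\|_{2,2}+\|g\|_{L^1_xL^2_t}.
\]
Finally, $\|\Gamma^1*g\|_{2,2}\lesssim\|g\|_{L^1_xL^2_t}$.
\end{lemma}

\section{Stability of Lax or undercompressive profiles}\label{L2}

We allow any $\ell$ until the end of this section. Define $v$ and $\delta$ by
\begin{equation}\label{phase}
v(x,t)=\tilde u(x+\delta_1(t),t)-U(x,\delta'(t)),\qquad \int\psi v\,dx=0 .
\end{equation}
With $b=\dot\delta_1$, the perturbation equation is
\begin{equation}\label{veq}
v_t=\cF(U+v)-\cF(U)+bv_x-\Phi\dot\delta .
\end{equation}

\begin{lemma}[Short-time theory]\label{short}
Let $\eps_1>0$ be small, and $\|u_0\|_{H^1}$ sufficiently small. There is a unique
local solution with $v\in C_tH^1\cap L^2_tH^2$ and $\delta\in C^1$, which continues
as long as
\begin{equation}\label{small}
\|v\|_{H^1}+|\delta'|\le\eps_1 .
\end{equation}
It satisfies $|\delta(0)|+\|v(0)\|_{H^1}\lesssim\|u_0\|_{H^1}$ and
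$|\dot\delta|\lesssim\|wv\|_{H^1}$. If $u_0\in L^1$, then $v\in C_tL^1$ and
$\|v(0)\|_1\lesssim\|u_0\|_1+\|u_0\|_{H^1}$.
\end{lemma}

{\bf The splitting.} Let $\chi_++\chi_-=1$ be a smooth partition of unity with
$\chi_\pm=0$ for $\pm x\le-1$. For either sign, put $u=\chi_\pm v$ and define $g$ by
\begin{equation}\label{far}
\begin{gathered}
u_t-L_\pm u=N_x+g,\qquad N=(B(u_\pm+u)-B_\pm)u_x-R(u)+bu,\\
R(u)=f(u_\pm+u)-f(u_\pm)-A_\pm u .
\end{gathered}
\end{equation}
Superscripts $\pm$ are added when both signs are in use. We have $g=0$ for
$\pm x\le-1$, while for $\pm x\ge1$
\[
g=\cF(U+v)-\cF(U)-\cF(u_\pm+v)-\Phi\dot\delta .
\]
Expanding $\cF(z)=B(z)z_{xx}+dB(z)(z_x,z_x)-df(z)z_x$ and using \eqref{prof}, we find
$|g|\lesssim w^4(|v|+|v_x|+|v_{xx}|+|v_x|^2+|\dot\delta|)$. So, under \eqref{small},
\begin{equation}\label{g}
\|w^{-3}g\|_2\lesssim\|wv\|_{H^2}.
\end{equation}
Now split
\[
u=Y+Z,\qquad Y=e^{L_\pm t}u(0)+\Gamma_x*N,\qquad Z=\Gamma*g .
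\]
We measure the solution near the shock by $\Lambda=\Lambda[v]$, where
\[
\Lambda[z](t)^2=\|wz(t)\|_{H^1}^2+\int_0^te^{-2\theta(t-s)}\|wz(s)\|_{H^2}^2\,ds .
\]
In particular,
\begin{equation}\label{gL}
|\dot\delta(t)|+\|w^{-1}g\|_{L^2(\R\times(t-1,t))}\lesssim\Lambda(t),
\end{equation}
with $g$ extended by zero to negative times.

In the next two lemmas, \eqref{small} holds on $[0,T]$ with $\eps_1$ sufficiently
small, and $E=\|v(0)\|_{H^1}$.

\begin{lemma}[Shock layer estimate]\label{core}
For a sufficiently small fixed $\theta>0$,
\[
\Lambda(t)\lesssim e^{-\theta t}E+\sum_\pm\int_0^te^{-\theta(t-s)}\|wY^\pm(s)\|_1\,ds .
\]
\end{lemma}

\begin{lemma}[Far-field estimate in $L^2$]\label{far2}
If $M=\|v\|_{X^1}$ is sufficiently small, then
\begin{align}
\|u\|_{X^1}&\lesssim E+M^2+\|w^{-1}g\|_{2,2},\label{f1}\\
\|wY\|_{2,1}&\lesssim E+M^2.\label{f2}
\end{align}
If also $T=\infty$, then $\liminf_{t\to\infty}\|v(t)\|_{H^1}=0$.
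\end{lemma}

The point is that $g$, which is linear in $v$, does not appear in \eqref{f2}.

\begin{proposition}\label{apriori}
If \eqref{small} holds on $[t_0,T]$ with $\eps_1$ sufficiently small, then
$\|v\|_{X^1[t_0,T]}\lesssim\|v(t_0)\|_{H^1}$.
\end{proposition}

{\bf Proof.} Equations \eqref{phase}--\eqref{veq} are autonomous, so we may take
$t_0=0$. Suppose that $M$ is small. By \eqref{gL}, Lemma \ref{core} and \eqref{f2},
\[
\|w^{-1}g\|_{2,2}\lesssim\|\Lambda\|_{L^2}+\|\Lambda\|_{L^\infty}
\lesssim E+\sum_\pm\|wY^\pm\|_{2,1}\lesssim E+M^2 .
\]
Adding \eqref{f1} for the two signs gives $M\le C(E+M^2)$. Since $M$ is continuous
in $T$, and $M\lesssim E\le\eps_1$ at $T=0$, continuous induction gives
$M\lesssim E$. \qed

\medskip
{\bf Proof of Theorem \ref{T1}.} For $\ell=1$ there is no parameter $\delta'$. By
Proposition \ref{apriori}, \eqref{small} therefore persists when $E_0$ is small.
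The solution is global and $\|v\|_{X^1}\lesssim E_0$. As
$|\dot\delta|\lesssim\|wv\|_{H^1}$, this gives the stated bound. By Lemma
\ref{far2}, $\|v(t_k)\|_{H^1}\to0$ along some sequence $t_k\to\infty$. Proposition
\ref{apriori} with $t_0=t_k$ then gives $\|v(t)\|_{H^1}\to0$, and hence
$\dot\delta(t)\to0$. \qed

\section{Profiles of general type}\label{L1}

For $\ell>1$ we must also keep $\delta'$ small, which we do by bounding
$\dot\delta$ in $L^1$. Let $E_0$ be as in Theorem \ref{T2}, and set
\[
\zeta=\|v(0)\|_{H^1}+\sup_{t\le T}\Big(\|v\|_1+\br t^{1/2}(\|v\|_\infty+\Lambda)\Big)
+\int_0^T\Lambda\,dt .
\]
While $E_0+\zeta$ is small, \eqref{gL} gives $|\delta|\lesssim E_0+\zeta$, and
Proposition \ref{apriori} gives $\|v\|_{X^1}\lesssim E_0$. So \eqref{small} persists.

For $t\ge2$, choose $s\in[t/2,t]$ with $\|v_x(s)\|_2\lesssim\zeta t^{-1/2}$. By
interpolation, $\|v(s)\|_2\le\zeta\br s^{-1/4}$. Proposition \ref{apriori}, started
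at $s$ (or at $0$ if $t\le2$), yields
\begin{equation}\label{decay}
\|v\|_{X^1[t,T]}\lesssim\zeta\br t^{-1/4}.
\end{equation}
Since $|N|\lesssim|u|(|u|+|u_x|+|b|)$, it follows that
\begin{equation}\label{N}
\|N\|_1\lesssim\zeta^2\br t^{-1/2},\qquad\|N\|_2\lesssim\zeta^2\br t^{-3/4}.
\end{equation}
Also $\|w^{-1}g\|_{1,2}\lesssim\zeta$, by \eqref{gL}.

\begin{lemma}[Far-field estimate in $L^1$]\label{far1}
If $E_0+\zeta$ is sufficiently small, then $\|wY\|_{1,1}\lesssim E_0+\zeta^2$. If
also $T=\infty$ and $\zeta\lesssim E_0$, then for $S\ge0$
\begin{equation}\label{tail}
\int_S^\infty\|wY\|_1\,dt\lesssim\|u_0\|_{L^1(|x|\ge S/C)}+E_0\br S^{-\nu}.
\end{equation}
\end{lemma}

{\bf Proof of Theorem \ref{T2}.} We show the following.

{\it Claim.} As long as $\zeta$ is sufficiently small, $\zeta\le C(E_0+\zeta^2)$.

Since $\zeta$ is continuous in $T$ and initially $O(E_0)$, the claim implies global
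existence and $\zeta\lesssim E_0$. This gives the first two bounds of the theorem.
By Lemma \ref{core},
\[
\int_t^\infty|\dot\delta|\,ds\lesssim E_0e^{-\theta t/2}
+\sum_\pm\int_{t/2}^\infty\|wY^\pm\|_1\,ds,
\]
so the third follows from \eqref{tail}.

{\it Proof of Claim.} By Lemma \ref{end},
$\|\Gamma_x(t)\|_p\lesssim t^{-1+1/(2p)}$. Using \eqref{N}, we get
$\|Y\|_1\lesssim E_0+\zeta^2$ and
\begin{align*}
\|Y(t)\|_\infty&\lesssim E_0\br t^{-1/2}+\zeta^2\int_0^{t/2}\frac{ds}{(t-s)\br s^{1/2}}
+\zeta^2\int_{t/2}^t\frac{ds}{(t-s)^{3/4}\br s^{3/4}}\\
&\lesssim(E_0+\zeta^2)\br t^{-1/2}.
\end{align*}
Lemmas \ref{core} and \ref{far1} now give
\[
\zeta_1:=\sup_{t\le T}\br t^{1/2}\Lambda+\int_0^T\Lambda\,dt\lesssim E_0+\zeta^2 .
\]

It remains to bound $Z=\Gamma*g$. First,
$\|Z\|_1\lesssim\|g\|_{1,1}\lesssim\zeta_1$. In $L^\infty$, for $t\ge2$, the times
$s\le t/2$ contribute $O(t^{-1/2}\|g\|_{1,1})$. Cover the remaining times by the
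intervals $t-s\in[k,k+1]$, $k=0,1,\dots$. On each,
$\|w^{-1}g\|_{L^2}\lesssim\zeta_1\br t^{-1/2}$ by \eqref{gL}. For $k=0$ we use
$\Gamma\in L^2(\R\times(0,1))$. For $k\ge1$ we use
$\cH(x-y,t-s)\lesssim\br y^6\cH(x,k)$ and $\sum_{k\ge1}\cH(x,k)\lesssim1$. Hence
$\|Z(t)\|_\infty\lesssim\zeta_1\br t^{-1/2}$. As $v=\sum_\pm(Y^\pm+Z^\pm)$, the
claim follows. \qed

\section{Counterexamples}\label{ex}

{\bf Proof of Theorem \ref{T3}.} All three examples contain Burgers' equation
$\omega_t+(\omega^2/2)_x=\omega_{xx}$, with profile $\bar\omega=-\tanh(x/2)$. The
other components of $\bar u$ vanish. The operator $L$ is diagonal, so its Evans
function is a product of scalar ones.

An entry $\partial_x^2-a\partial_x$, $a\ne0$, contributes no zero in
$\operatorname{Re}\lambda\ge0$. An entry $z\mapsto z_{xx}-(c\bar\omega z)_x$, $c>0$,
contributes only a simple zero at the origin. Indeed, its integrated form
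$\partial_x^2-c\bar\omega\partial_x$ is conjugate to
$\partial_x^2-(c^2\bar\omega^2/4-c\bar\omega'/2)$, and the potential in parentheses
is bounded below by a positive constant. This gives ($\mathcal D$) in each case.

\smallskip
(i) Choose $d\ge2$ with $2d/p<d-1$. Adjoin to Burgers' equation
\[
\partial_tz_j+(2+c_j)\partial_xz_j+\partial_xn_j=\partial_x^2z_j,\qquad0\le j\le d,
\]
where $c_0=0$ and $c_j=1/j$ for $j\ge1$, while $n_0=n_1=0$ and $n_j=z_0z_{j-1}$ for
$j\ge2$. The speeds are distinct and nonzero. Every profile has $z=0$, as one sees
successively in $j$, so $\bar u$ is a Lax profile with $\ell=1$. We perturb only
$z$, and work in the frame moving with speed $2$.

Consider first the periodic data $z_0=z_1=2\eps\cos kx$, $z_j=0$ for $j\ge2$, where
$0<\eps,k<1$. Then $z_0=2\eps e^{-k^2t}\cos kx$. For $j\ge1$, $z_j$ is a
trigonometric polynomial of degree $j$ in $kx$. Since $jc_j=1$, its coefficient of
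$e^{ijkx}$ is
\[
\eps(-i\eps/k)^{j-1}\alpha_j(k^2t)e^{-ikt},
\]
where $\alpha_1(\tau)=e^{-\tau}$ and, for $j\ge2$,
\[
\alpha_j'+j^2\alpha_j=je^{-\tau}\alpha_{j-1},\qquad\alpha_j(0)=0 .
\]
In particular $\alpha_d(1)>0$. So at $t=k^{-2}$ the mean of $|z_d|$ over a period
is at least $\alpha_d(1)\eps^dk^{1-d}$.

Now multiply the data by $\chi(k^2x)$, with $\chi\in C_c^\infty$ equal to $1$ on
$[-2d-1,2d+1]$. For $t\le k^{-2}$, Duhamel's formula bounds both solutions by a
fixed power of $1/k$. For these times, the heat kernels with speeds $c_j$, and
their derivatives, have mass $O(e^{-c/k^2})$ outside $|x|\le2k^{-2}$. By induction
on $j\ge1$, the two versions of $z_j$ differ by $O(e^{-c'/k^2})$ on
$|x|\le(2(d-j)+1)k^{-2}$.

Take $\eps=k^{2/p}/|\log k|$ and let $k\to0$. The localized data have $W^{s,p}$
norm $O(\eps k^{-2/p})\to0$, whereas
$\|z_d(k^{-2})\|_q\gtrsim\eps^dk^{1-d}\to\infty$.

\smallskip
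(ii) Take Burgers' equation alone, and $u_*=\br x^{-1}$. Given $\mu>0$, choose a
compactly supported perturbation of mass $\mu$ lying between $0$ and $\eps u_*$.
The corresponding solution converges uniformly to $\bar\omega(\cdot-\mu/2)$
\cite{IO}. The comparison principle and Theorem \ref{T1} give
$\liminf\delta(t)\ge\mu/2$, and $\mu$ is arbitrary.

\smallskip
(iii) Adjoin $z_t+(2\omega z)_x=z_{xx}$. All characteristics are incoming, and the
profiles are the translates of $(\bar\omega,c\operatorname{sech}^4(x/2))$, so
$\ell=2$. Take $u_*=(0,\br x^{-1})$, so that $\omega\equiv\bar\omega$. The equation
for $z$ is self-adjoint in $L^2(\cosh^4(x/2)\,dx)$. Hence compactly supported data
of mass $\mu$ converge locally uniformly to the multiple of
$\operatorname{sech}^4(x/2)$ with mass $\mu$. Comparison as in (ii) gives
$z(0,t)\to\infty$. \qed

\section{Technical lemmas}\label{tech}

\subsection{Endstate estimates}

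{\bf Proof of Lemma \ref{end}.} Let $P(\xi)=-i\xi A_\pm-\xi^2B_\pm$. For small
$\xi$, (H2) gives analytic eigenprojections $\pi_j(\xi)$ and eigenvalues
$\lambda_j=-ia_j\xi-\beta_j\xi^2+O(\xi^3)$. Together with (H1), (H3) and
compactness, this gives $|e^{tP(\xi)}|\lesssim e^{-c\xi^2t}$ for all real $\xi$.

For $t\le1$, the $r$th $\xi$-derivative of $e^{tP}$ is $O(t^{r/2}e^{-c\xi^2t})$. For
$t\ge1$ and $\xi$ away from zero, it is $O(e^{-ct(1+\xi^2)})$. The same holds for
$\hat K$. For $t\ge1$ and small $\xi$, Cauchy's estimate on discs of radius
$ct^{-1/2}$ bounds the $r$th derivative of
\[
e^{(\lambda_j+ia_j\xi)t}\pi_j(\xi)-e^{-\beta_j\xi^2t}\pi_j(0)
\]
by $Ct^{(r-1)/2}e^{-c\xi^2t}$. Fourier inversion with six integrations by parts
gives the pointwise bounds.

Plancherel's theorem bounds the contributions of $z(0)$ and $F$ to
$\|z\|_{\infty,2}+\|z_x\|_{2,2}$. Since $\cH$ is uniformly integrable in each
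variable separately, Schur's test bounds the map from $z(0)\in L^2$ to
$z\in L^\infty_xL^2_t$. By duality, the map from $g\in L^1_xL^2_t$ to
$z\in L^\infty_tL^2_x$ is bounded. Young's inequality in $t$ bounds the
contribution of $g$ to $\|z\|_{L^\infty_xL^2_t}$.

The three remaining bounds are those of $\Gamma_x*F$ in $L^\infty_xL^2_t$, and of
$\Gamma_x*g$ and $\Gamma^1*g$ in $L^2_tL^2_x$. Let $\tilde\Gamma(\xi,\tau)$,
$\tilde\Gamma^1(\xi,\tau)$ be the space-time Fourier transforms of the kernels,
extended by zero to $t<0$. By the Plancherel, Cauchy--Schwarz and Minkowski
inequalities, it suffices that $|\xi\tilde\Gamma|+|\tilde\Gamma^1|$ be bounded in
$L^2_\xi$, uniformly in $\tau$. Away from $\xi=0$ this quantity is $O(|\xi|^{-1})$.
For small $\xi$, the expansions above bound it by
$C\sum_j|\xi|/(|\tau+a_j\xi|+\xi^2)$. Where $|\tau+a_j\xi|\ge|a_j\xi|/2$, the $j$th
term is bounded. Elsewhere $|\xi|$ is comparable to $|\tau|$, and
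$\int\tau^2(|\tau+a_j\xi|+\tau^2)^{-2}d\xi\lesssim1$. The scalar operators $\cL_j$
are a special case. \qed

\subsection{Short-time theory and the shock layer}

Let $\mathcal B$ be $B(\bar u(x))$ or $B_\pm$. By (H1), the equation
$\Sigma\mathcal B+\mathcal B^T\Sigma=2I$ has a uniformly positive symmetric
solution $\Sigma(x)$, bounded in $C^1$. If $z_t-\mathcal Bz_{xx}=F$, integration by
parts and interpolation give
\begin{equation}\label{energy}
\frac d{dt}\int\big(|wz|^2+(wz)_x\cdot\Sigma(wz)_x\big)dx+c\|wz\|_{H^2}^2
\lesssim\|wz\|_2^2+\|wF\|_2^2 .
\end{equation}
The same holds with $w$ replaced by $1$, and with $\bar u$ replaced by a nearby
profile.

\medskip
{\bf Proof of Lemma \ref{short}.} The unweighted form of \eqref{energy} gives
maximal $L^2$ regularity for the linearization at any $\bar u^\delta$ with
$\delta'$ small. On a unit time interval, the nonlinear remainder maps a small ball
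of $C_tH^1\cap L^2_tH^2$ to $L^2_tL^2_x$ with small Lipschitz constant. Contraction
mapping gives existence, uniqueness and continuation.

The $\delta$-derivative of the constraint in \eqref{phase} is close to $-I$, so the
implicit function theorem determines $\delta\in C^1$ and gives the initial bounds.
Testing \eqref{veq} with $\psi$ and integrating by parts once gives the bound on
$\dot\delta$.

Finally, write \eqref{far} for $\tilde u-\bar u$, that is, with $\delta\equiv0$. On
bounded time intervals, $N\in L^\infty_tL^1_x$ and $g\in L^2_tL^1_x$. So Duhamel's
formula gives continuity in $L^1$. \qed

\medskip
{\bf Proof of Lemma \ref{core}.} Write
$[F]^2=\int_0^te^{-2\theta(t-s)}\|F(s)\|_2^2\,ds$, and let $o(1)$ denote quantities
tending to zero with $\eps_1$. Expanding $\cF$ as before, and using
$\|wv_x^2\|_2\le\|v_x\|_2\|wv_x\|_\infty$, we have
\begin{equation}\label{o1}
\|w(v_t-Lv+\Phi_0\dot\delta)\|_2+\|wN_x^\pm\|_2\le o(1)\|wv\|_{H^2}.
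\end{equation}
Apply \eqref{energy} to $v$ and to $Y^\pm$, absorbing first derivatives by
interpolation. For small $\theta$, this gives
\begin{equation}\label{smooth}
\Lambda\lesssim e^{-\theta t}E+[wv],\qquad
\Lambda[Y^\pm]\lesssim e^{-\theta t}E+[wY^\pm]+o(1)\Lambda .
\end{equation}

Choose smooth cutoffs $\tilde\chi_\pm$ equal to $1$ for $\pm x\ge-1$ and to $0$ for
$\pm x\le-2$. Then $z=v-\sum_\pm\tilde\chi_\pm Y^\pm$ has $z(0)=0$ and solves
$z_t-Lz=-\Phi_0\dot\delta+S_1+S_2$, where
\begin{align*}
S_1&=\sum_\pm\big(L(\tilde\chi_\pm Y^\pm)-\tilde\chi_\pm L_\pm Y^\pm\big),\\
S_2&=v_t-Lv+\Phi_0\dot\delta-N_x^+-N_x^- .
\end{align*}
By \eqref{prof}, $\|w^{-1}S_1\|_2\lesssim\sum_\pm\|wY^\pm\|_{H^2}$. For $\pm x\ge1$
we have $S_2=g^\pm+(L_\pm-L)v+\Phi_0\dot\delta$, so
$\|w^{-3}S_2\|_2\lesssim\|wv\|_{H^2}$. Combining this with \eqref{o1},
\[
\|w^{-1}S_2\|_2^2\le\|w^{-3}S_2\|_2\|wS_2\|_2\le o(1)\|wv\|_{H^2}^2 .
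\]
Since $\Pi v=0$ and $(I-\Pi)e^{Lt}\Phi_0=0$,
\[
v=(I-\Pi)\sum_\pm\tilde\chi_\pm Y^\pm+\int_0^t(I-\Pi)e^{L(t-s)}(S_1+S_2)\,ds .
\]
Thus \eqref{locdecay} and Young's inequality give
$[wv]\lesssim\sum_\pm\Lambda[Y^\pm]+o(1)\Lambda$. By \eqref{smooth},
\[
\Lambda_*:=\Lambda+\Lambda[Y^+]+\Lambda[Y^-]\lesssim e^{-\theta t}E+\sum_\pm[wY^\pm].
\]
Finally, $\|wY\|_2^2\le\|wY\|_1\|wY\|_\infty\lesssim\|wY\|_1\Lambda_*$. So
$\Delta=\sup_{s\le t}e^{\theta s}\Lambda_*(s)$ satisfies
\[
\Delta^2\lesssim E^2+\Delta\sum_\pm\int_0^te^{\theta s}\|wY^\pm\|_1\,ds,
\]
which proves the lemma. \qed

\subsection{The far field in $L^2$}

Let $e_j$ be the coordinate vectors, and $\varphi_{ij}(s)=R_i(se_j)$. These
functions are $C^2$, and vanish together with their first derivatives at $0$. Write
$\varphi_i=\varphi_{ii}$, modified outside a neighborhood of $0$ so that
$|\varphi_i'(s)|\le\min(|a_i|/4,C|s|)$ everywhere. Fix $\kappa>0$ with
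$\kappa\le\eta/2$ and $\beta_i\kappa\le|a_i|/4$ for all $i$.

\begin{lemma}\label{scalar}
Let $z\in C_tL^2\cap L^2_tH^1$ solve $\cL_iz+\varphi_i(z)_x=F_x+h+g$. Then
\[
\|z\|_X\lesssim\|z(0)\|_2+\|F\|_{2,2}+\|h\|_{1,2}+\|g\|_{L^1_xL^2_t}.
\]
If $g=0$, then with $\omega_i=\min(1,e^{-\kappa x\operatorname{sgn}a_i})$,
\[
\|w^{1/2}z\|_{2,2}\lesssim\|z(0)\|_2+\|\omega_iF\|_{2,2}+\|h\|_{1,2}.
\]
\end{lemma}

{\bf Proof.} By reflection we may assume $a_i>0$. Let
$\phi=(1+e^{2\kappa(x-x_0)})^{-1}$, so that $0<-\phi'\le2\kappa\phi$ and
$|\phi''|\le2\kappa|\phi'|$. Let $\Psi(z)=\int_0^zs\varphi_i'(s)\,ds$, so that
$|\Psi|\le a_iz^2/8$. Multiplying the equation by $\phi z$ gives
\begin{multline*}
\frac12\frac d{dt}\int\phi z^2+\beta_i\int\phi z_x^2
+\int\Big(|\phi'|\big(\tfrac{a_i}2z^2+\Psi(z)\big)-\tfrac{\beta_i}2\phi''z^2\Big)\\
=-\int F(\phi z)_x+\int\phi z(h+g).
\end{multline*}
The last integrand on the left is at least $a_i|\phi'|z^2/8$. Therefore
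\[
\sup_t\int\phi z^2+\iint(\phi z_x^2+|\phi'|z^2)
\lesssim\|z(0)\|_2^2+\|\phi^{1/2}F\|_{2,2}^2+\|h\|_{1,2}^2+\iint|zg| .
\]
Taking $x_0=0$ gives the second assertion. For the first, take the supremum over
$x_0$, and use $z(x_0)^2\lesssim\int_{|x-x_0|<1}(z^2+z_x^2)$ and
$\iint|zg|\le\|z\|_X\|g\|_{L^1_xL^2_t}$. \qed

\medskip
{\bf Proof of Lemma \ref{far2}.} Put $D=\|w^{-1}g\|_{2,2}$. By \eqref{g} and Lemma
\ref{short}, $\|u\|_{X^1}+\|b\|_{L^2}+D\lesssim M$. Also
$\|g\|_{L^1_xL^2_t}\lesssim D$. Define
\[
m=\sum_{j\ne k}|u_ju_k|,\qquad\cR=m+|u||u_x|+|b||u|+|u|^3 .
\]
Adding one coordinate of $u$ at a time and bounding second differences, we get
$|R(u)-\sum_jR(u_je_j)|\lesssim m$. Thus
\[
N_i=-\sum_j\varphi_{ij}(u_j)+F_i,\qquad|F|\lesssim\cR .
\]

{\it Transversal interactions.} Let $\varphi\in C^2$ with
$\varphi(0)=\varphi'(0)=0$. Multiplying the $j$th component of \eqref{far} by
$\varphi'(u_j)$ gives
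\begin{equation}\label{star}
(\partial_t+a_j\partial_x)\varphi(u_j)=\partial_xP_j+Q_j,
\end{equation}
where
\begin{align*}
P_j&=\varphi'(u_j)(B_\pm u_x+F)_j-\int_0^{u_j}\varphi'\varphi_{jj}'\,ds,\\
Q_j&=-\varphi''(u_j)\,\partial_xu_j\,(B_\pm u_x+F)_j
-\sum_{k\ne j}\varphi'(u_j)\varphi_{jk}'(u_k)\partial_xu_k+\varphi'(u_j)g_j .
\end{align*}
Consequently,
\[
|P_j|\lesssim|u_j|(|u_x|+\cR+u_j^2),\qquad|Q_j|\lesssim|u_x|(|u_x|+\cR)+|u||g| .
\]
Let $\mathcal I=\|m\|_{2,2}$. Since
$\||u|^3\|_{2,2}\le\|u\|_{\infty,2}\|u\|_{4,\infty}^2$, we have
$\|\cR\|_{2,2}\lesssim\mathcal I+M^2$. The norms of $u_x$ and $wu$ in $L^2_tH^1_x$
are $O(M)$, so
\[
\|Q_j\|_{1,1}+\|Q_j\|_{1,2}\lesssim M(M+\mathcal I).
\]
Take $\varphi(s)=s^2$ and $i\ne j$. By \eqref{star},
\begin{multline*}
\frac d{dt}\iint_{x<y}u_i(x)^2u_j(y)^2\,dx\,dy
=-(a_i-a_j)\int u_i^2u_j^2+\int(P_iu_j^2-P_ju_i^2)\\
+O\big(M^2(\|Q_i\|_1+\|Q_j\|_1)\big).
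\end{multline*}
Here $|P_i|u_j^2\lesssim m\,(M|u_x|+M\cR+|u|^3)$. Integrating in time and using
$a_i\ne a_j$, we get
$\mathcal I^2\lesssim M^3(M+\mathcal I)+M\mathcal I(M+\mathcal I)$. For small $M$,
it follows that $\mathcal I\lesssim M^2$.

{\it Quadratic correction.} Set
\[
q_i=\sum_{j\ne i}\frac{\varphi_{ij}(u_j)}{a_i-a_j},\qquad\|q\|_X\lesssim M^2 .
\]
Applying \eqref{star} with $\varphi=\varphi_{ij}$, we obtain
\begin{equation}\label{nf}
\partial_xN_i+\cL_iq_i=-\partial_x\varphi_i(u_i)+\partial_xF_i'+h_i,
\end{equation}
where $h_i$ is a linear combination of the corresponding terms $Q_j$, and
\begin{equation}\label{h}
|F'|\lesssim\cR,\qquad\|\cR\|_{2,2}+\|h\|_{1,1}+\|h\|_{1,2}\lesssim M^2 .
\end{equation}

{\it Linear correction.} We have
$|N_x|\lesssim|u||u_{xx}|+|u_x|(|u|+|u_x|+|b|)$, so $\|N_x\|_{2,2}\lesssim M^2$. Put
$W_i=K_i*g_i$. Lemma \ref{end}, applied to $Y_x$, $Z$, $Z_x$, $W$ and $W_x$, gives
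\begin{equation}\label{YZ}
\|Y_x\|_X\lesssim E+M^2,\qquad\|Z\|_{X^1}+\|W\|_{X^1}+\|Z-W\|_{2,2}\lesssim D .
\end{equation}
In particular $\|Y\|_{X^1}\lesssim M$. The function
$e^{-\kappa x\operatorname{sgn}a_i}K_i(\cdot,t)$ has mass
$e^{-(|a_i|\kappa-\beta_i\kappa^2)t}$, so also
\begin{equation}\label{W}
\|\omega_iW_i\|_{2,2}\lesssim D .
\end{equation}

Now $\cL_iY_i=\sum_{j\ne i}B_{ij}\partial_x^2Y_j+\partial_xN_i$. To remove the first
term, let $J=(1-\partial_x^2)^{-1}$, which is convolution with $e^{-|x|}/2$, and set
\[
p_i=\sum_{j\ne i}\frac{B_{ij}}{a_i-a_j}J\partial_xY_j .
\]
Then $\|p\|_X\lesssim E+M^2$ and $\|p\|_{2,2}+\|p\|_{\infty,\infty}\lesssim M$. We have
\begin{align*}
(\partial_t+a_i\partial_x)J\partial_xY_j
&=(a_i-a_j)J\partial_x^2Y_j+\partial_xJ(B_\pm Y_{xx}+N_x)_j,\\
(1-J)Y_{xx}&=-\partial_x(J\partial_xY_{xx}).
\end{align*}
Hence $\cL_i(Y_i-p_i)=\partial_xN_i+\partial_xF_i''$, where
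\[
\|F''\|_{2,2}\lesssim\|Y_{xx}\|_{2,2}+\|N_x\|_{2,2}\lesssim E+M^2 .
\]

{\it Scalar equations.} Define $\hat Y=Y-p+q$ and $V=\hat Y+W$. Both are $O(M)$ in
$L^\infty_t(L^2\cap L^\infty)$, and both are initially $O(E)$ in $L^2$. Moreover,
\begin{equation}\label{uV}
u-V=(Z-W)+p-q .
\end{equation}
It follows that
\[
\|\varphi_i(u_i)-\varphi_i(V_i)\|_{2,2}
\lesssim M\big(\|Z-W\|_{2,2}+\|p\|_{2,2}\big)+M\|u\|_{4,\infty}^2\lesssim M^2 .
\]
By \eqref{nf} there is therefore $\hat F$, with $\|\hat F\|_{2,2}\lesssim E+M^2$,
such that
\begin{align}
\cL_iV_i+\partial_x\varphi_i(V_i)&=\partial_x\hat F_i+h_i+g_i,\label{Veq}\\
\cL_i\hat Y_i+\partial_x\varphi_i(\hat Y_i)
&=\partial_x\big(\hat F_i+\varphi_i(\hat Y_i)-\varphi_i(V_i)\big)+h_i .\label{Yeq}
\end{align}
Lemma \ref{scalar} applied to \eqref{Veq} gives $\|V\|_X\lesssim E+M^2+D$. With
\eqref{YZ} and \eqref{uV}, this proves \eqref{f1}.

In \eqref{Yeq}, $|\varphi_i(\hat Y_i)-\varphi_i(V_i)|\lesssim M|W_i|$. By \eqref{W}
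and the second part of Lemma \ref{scalar},
$\|w^{1/2}\hat Y\|_{2,2}\lesssim E+M^2$. The functions $p$ and $q$ obey the same
bound, and \eqref{f2} follows by the Cauchy--Schwarz inequality.

{\it Convergence.} Suppose $T=\infty$, and let $\eps>0$. Choose $t_1$ so that the
norms $\|\hat F\|_{2,2}$, $\|h\|_{1,2}$ and $\|w^{-1}g\|_{2,2}$ over $t\ge t_1$ are
below $\eps$. Write $V(t_1)=V^1+V^2$ with $V^1\in L^1$ and $\|V^2\|_2\le\eps$. Let
$\tilde V$ solve \eqref{Veq} for $t\ge t_1$, with the same sources and with data
$V^2$. It exists globally because the $\varphi_i$ are globally Lipschitz. By Lemma
\ref{scalar}, $\|\tilde V\|_X\lesssim\eps$.

The $L^1$ contraction property of scalar viscous conservation laws gives
$\|V-\tilde V\|_1\lesssim\|V^1\|_1$. By Nash's inequality
$\|z\|_2^6\lesssim\|z\|_1^4\|z_x\|_2^2$, the function $\|V-\tilde V\|_2^6$ is
integrable in time. So are $\|v_x\|_2^6$ and, by \eqref{uV}, $\|u-V\|_2^6$. Summing
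these functions over both signs, we conclude that
$\liminf\|v\|_{H^1}\lesssim\eps$. \qed

\subsection{The far field in $L^1$}

{\bf Proof of Lemma \ref{far1}.} Fix $t_0\in[0,T]$, and let all convolutions and
time integrals start at $t_0$. The functions $g$, $h$, $q$ and $\cR$ do not depend
on the starting time. So \eqref{decay} and \eqref{h}, applied on $[t_0,T]$, give
\begin{equation}\label{htail}
\|h\|_{1,1}\lesssim\zeta^2\br{t_0}^{-1/2}.
\end{equation}
By \eqref{nf},
\begin{equation}\label{KN}
K_i*\partial_xN_i=\partial_xK_i*(F_i'-\varphi_i(u_i))+K_i*h_i-q_i
+e^{(t-t_0)(\beta_i\partial_x^2-a_i\partial_x)}q_i(t_0).
\end{equation}

{\it A majorant for $u$.} Let $\bar K_i$ be the heat kernel with speed $a_i$ and
diffusion coefficient $2\max_j\beta_j$, and let $k_i=t^{-1/2}\bar K_i$. Then
$K_i\lesssim\bar K_i\lesssim\cH$ and $|\partial_xK_i|\lesssim k_i$. Let $\mu$ be the
measure with density $|u(t_0)|$ on the line $t=t_0$ and density $|g|+|h|$ above it.
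Its mass is $O(\zeta)$. Put $\Theta_i=\bar K_i*\mu$.

The semigroup property, and the bound
$\int_r^t(t-s)^{-1/2}s^{-1/2}ds\lesssim(1-r/t)^{1/2}$, give
\begin{equation}\label{semi}
k_i*(t^{-1/2}\Theta_i)\lesssim\iint(1-r/t)^{1/2}\,\bar K_i(x-y,t-r)\,d\mu(y,r)\le\Theta_i .
\end{equation}
For $i\ne j$, the integral $\int\bar K_i(x-y,t-r)\bar K_j(x-y',t-r')\,dx$ is a heat
kernel in the time $2t-r-r'$, with speed $(a_i-a_j)/2\ne0$. Its time integral is
uniformly bounded, and so
\begin{equation}\label{trans}
\|\Theta_i\Theta_j\|_{1,1}\lesssim\zeta^2,\qquad i\ne j .
\end{equation}

Insert $\Gamma=K+\Gamma^1$ and \eqref{KN} in Duhamel's formula for \eqref{far}. This
gives
\begin{gather*}
|u_i|\le C_0\Theta_i+Ck_i*(u_i^2+\cR)+C\mathcal E,\\
\mathcal E=|u|^2+(\br t^{-1/2}\cH)*\mu+\cH_1*|N| .
\end{gather*}
Define $\rho_i=\max(|u_i|-2C_0\Theta_i,0)$, $\rho=\sum_i\rho_i$, and
$\cR'=\cR+|u|\rho$. Since $|u|\lesssim\zeta\br t^{-1/2}$,
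\begin{equation}\label{sq}
u_i^2\lesssim\zeta t^{-1/2}\Theta_i+|u|\rho,\qquad
m\lesssim\sum_{i\ne j}\Theta_i\Theta_j+|u|\rho .
\end{equation}
For small $\zeta$, \eqref{semi} bounds the contribution of $\Theta_i$ to
$Ck_i*u_i^2$ by $C_0\Theta_i$. Hence $\rho_i\lesssim\mathcal E+k_i*\cR'$.

Let $\gamma=1/4-\nu>0$, and set
\[
I_1=\iint\br t^{-1/2-\gamma}\rho,\qquad I_2=\iint\br t^{-\gamma}\cR' .
\]
By \eqref{N}, the first and last terms of $\mathcal E$ have $L^1_x$ norm
$O(\zeta^2\br t^{-1/2}\log(2+t))$. The middle term contributes $O(\zeta)$ to $I_1$.
Since $\int_s^\infty\br t^{-1/2-\gamma}(t-s)^{-1/2}dt\lesssim\br s^{-\gamma}$, we get
$I_1\lesssim\zeta+I_2$.

By \eqref{decay}, the integral of $|u||u_x|+|u|^3+|b||u|$ over any dyadic time strip
is $O(\zeta^2)$. With \eqref{trans} and \eqref{sq}, this gives
$I_2\lesssim\zeta^2+\zeta I_1$. Therefore
\begin{equation}\label{I2}
I_2\lesssim\zeta^2 .
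\end{equation}

{\it Weighted source bounds.} We claim that, for $S\ge0$,
\begin{equation}\label{src}
\iint_{t\ge S}\big(\br y^{-1}|u|^2+\br y^{-1/2}\cR'\big)\,dy\,dt\lesssim\zeta^2\br S^{-\nu}.
\end{equation}
Indeed, $\cR'\lesssim|u|^2+|u_x|^2+b^2$, and by \eqref{decay}
\[
\sup_y\int_S^T\big(|u|^2+|u_x|^2+b^2\big)dt\lesssim\zeta^2\br S^{-1/2}.
\]
Consider a strip $S\le t\le2S+1$. The first term of \eqref{src} contributes
$O(\zeta^2\br S^{-1/2}\log(2+S))$: use the last bound for $|y|\le\br S$, and
$\|u\|_2^2\lesssim\zeta^2\br t^{-1/2}$ elsewhere. The part of the second term where
$\br y\le\br t^{1/2}$ contributes $O(\zeta^2\br S^{-1/4})$. These bounds may be
summed dyadically. Where $\br y>\br t^{1/2}$ and $t\ge S$, we have
$\br y^{-1/2}\le\br S^{-\nu}\br t^{-\gamma}$, and \eqref{I2} applies. This proves
\eqref{src}.

{\it The bound on $Y$.} Let $\mu'$ be the measure with density $|Y(t_0)|+|u(t_0)|$
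on $t=t_0$ and density $|h|$ above it. Use \eqref{KN}, \eqref{semi}, \eqref{sq} and
$|N|\lesssim|u|^2+\cR$ in Duhamel's formula for $Y$. We obtain
\begin{equation}\label{Ypt}
\begin{aligned}
|Y|\lesssim{}&\cH*\mu'+\zeta\iint(1-r/t)^{1/2}\,\cH(x-y,t-r)|g(y,r)|\,dy\,dr\\
&+|u|^2+\cH_1*|u|^2+(t^{-1/2}\cH)*\cR' .
\end{aligned}
\end{equation}
For $t_0=0$, the mass of $\mu'$ is $O(E_0+\zeta^2)$. Multiply by $w$ and integrate,
using \eqref{Hint} and \eqref{src} with $S=0$. This gives
$\|wY\|_{1,1}\lesssim E_0+\zeta^2$.

{\it The tail estimate.} Now let $T=\infty$ and $\zeta\lesssim E_0$. We may assume
that $S$ is large. Take $t_0=S^{1/2}$, and integrate $w$ times \eqref{Ypt} over
$t\ge S$. The terms are bounded as follows.

The term in $g$ is $O(\zeta S^{-1/2}\|\br y^{1/2}g\|_{1,1})=O(E_0S^{-1/2})$, by
\eqref{Hint} with $\alpha=-\frac12$. In the second line of \eqref{Ypt}, the term
$|u|^2$ and the sources at times $s\ge S/2$ contribute $O(E_0S^{-\nu})$, by
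\eqref{Hint} and \eqref{src}. For earlier sources $t-s\ge S/2$, so they contribute
at most
\[
CS^{-1}\int_{t_0}^S\|u\|_2^2\,ds+CS^{-1/2}\int_{t_0}^S\|\cR'\|_1\,ds
\lesssim E_0S^{-1/2+\gamma}.
\]
In $\cH*\mu'$, the density $|h|$ contributes $O(E_0S^{-1/4})$ by \eqref{htail}. If
$c>0$ is small relative to $\min|a_j|$, the mass on $t=t_0$ in $|y|\le2cS$
contributes $O(E_0S^{-2})$, by the definition of $\cH$.

It remains to bound the mass on $t=t_0$ in $|y|\ge2cS$. Let $0\le\varpi\le1$ vanish
for $|y|\le cS$, equal $1$ for $|y|\ge2cS$, and have Lipschitz constant $O(1/S)$.
Set
\[
\Xi=\sup_{0\le t\le t_0}\big(\|\varpi u\|_1+\|\varpi Y\|_1\big).
\]
We use Duhamel's formula from time $0$. The kernel $\cH(\cdot,t)$ has first moment
$O(\br t)$, so commuting $\varpi$ through the convolutions costs
$O(E_0t_0/S)$ in total. Also $\|\varpi g\|_{1,1}\lesssim E_0/S$. Therefore
\[
\Xi\lesssim\|\varpi u(0)\|_1+E_0S^{-1/2}
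+\Xi\,\sup_t\int_0^t\frac{\|u\|_\infty+\|u_x\|_\infty+|b|}{(t-s)^{1/2}}\,ds .
\]
The last supremum is $O(E_0)$. For $u$ and $b$, this follows from their
$\br s^{-1/2}$ decay. For $u_x$, apply H\"older's inequality with
$\|u_x\|_{2,\infty}\lesssim E_0$ on $[0,t/2]$, and with
$\|u_x\|_{4,\infty}\lesssim E_0\br t^{-1/4}$ on $[t/2,t]$. So the last term can be
absorbed.

Finally, \eqref{prof} and $|\delta(0)|\lesssim E_0$ give
$\|\varpi u(0)\|_1\lesssim\|u_0\|_{L^1(|x|\ge S/C)}+E_0/S$. This proves
\eqref{tail}. \qed

\end{document}
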